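# Invariant Tori and Absence of Diffusion in Nonlinear Disordered Particle Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study localized excitations of the disordered quartic Klein-Gordon chain, finite or infinite, at any fixed disorder strength. The initial state is a localized profile of amplitude $A$, such as a single-site excitation, plus exponentially decaying noise whose size is an arbitrary power of $A$. We prove that, with probability tending to one as $A\to0$, the orbit lies on a KAM torus and stays exponentially localized for all time. In particular, its second moment is bounded. The estimates are uniform in the length of the chain. The torus has maximal dimension for a finite chain and infinite dimension for the infinite chain.

**Simulations of disordered nonlinear chains show wave packets that keep spreading for as long as they can be followed, and this has been taken as evidence against regular motion in such chains. Others have conjectured that a weak excitation has a positive probability of lying on an invariant torus and never spreading. No finite computation can settle the matter. For chains with harmonic coupling, the available theorems cover either finite times or exceptional initial states. Here we show that regular, permanently localized motion is the typical behavior of the Klein-Gordon chain at small amplitude. The proof rests on an identity: a change in the amplitude of one mode, combined with a suitable change of the disorder, shifts the frequency of that mode alone to leading order.**

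## I. Introduction

The normal modes of a disordered harmonic chain are exponentially localized, so a wave packet cannot spread. When a nonlinearity couples the modes, simulations find that the second moment of the energy distribution grows like $m_2\sim t^{1/3}$ [1,2]. Antonopoulos, Bountis, Skokos and Drossos [3] followed single-site excitations of a Klein-Gordon (KG) chain of 1000 particles up to $t=10^9$, at energies $0.4$ and $1.5$. From the statistics of sums of positions they inferred that the motion stays away from Kolmogorov-Arnold-Moser (KAM) tori and spreads chaotically forever.

A different picture was proposed by Johansson, Kopidakis and Aubry [4]. They conjectured, for the random discrete nonlinear Schrödinger (DNLS) equation, that a small initial state lies on an infinite-dimensional torus with positive probability. Related arguments appear in Refs. [5,6].

The rigorous results closest to this question are of three kinds.

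- *Tori in models without a fixed harmonic coupling.* Fröhlich, Spencer and Wayne [7] and Pöschel [8] constructed infinite-dimensional tori when the unperturbed frequencies are independent parameters. Dolgopyat, Fayad and Paradela [9] recently treated weakly interacting particles with decaying masses.
- *Special solutions with harmonic coupling.* Bourgain and Wang [10], and at arbitrary disorder Liu and Wang [11], constructed finite-dimensional tori for the DNLS equation. These contain only exceptional initial states.
- *Slow transport.* Following Refs. [12,13], Mi, Sun, Wang and Zhao [14] bounded the second moment of all normalized localized DNLS states up to times $\exp(\mathrm{const}\cdot\ln^2\varepsilon/\ln|\ln\varepsilon|)$. There both hopping and nonlinearity are at most $\varepsilon$. De Roeck, Huveneers and Prośniak [15] treated the thermal KG chain at fixed coupling, on time scales given by any inverse power of the anharmonicity. Without harmonic coupling, Ref. [16] shows at every energy that the peak of a packet decays more slowly than any power of time. It gives no bound on $m_2$.

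In this paper we prove localization for all time, for most initial states in a localized ensemble of small amplitude, in the model of Ref. [3] with any harmonic coupling. To our knowledge, no earlier result covers infinite time and typical data in the presence of harmonic coupling. Our theorem establishes the KG version of the conjecture of Ref. [4] for slightly randomized initial states.

The obstacle is that the mode frequencies are not independent parameters. We have no useful lower bound on their Jacobian with respect to the disorder, nor on their Jacobian with respect to the amplitudes. Identity (14) below shows that these two matrices cannot degenerate in the same direction, and this suffices. The other ideas are borrowed. We use Arnold's iteration [17], introduce distant oscillators gradually as in Refs. [7,8], and prepare the iteration by a Birkhoff normal form as in Ref. [18]. The treatment of low-order resonances follows an idea of Ref. [15].

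Section II proves a KAM theorem whose constants do not depend on the number of degrees of freedom. Section III states the main theorem and proves it. Section IV discusses its scope.

## II. Construction of Invariant Tori for Arbitrarily Many Degrees of Freedom

Consider $N<\infty$ oscillators $z_j=\sqrt{I_j}\,e^{-i\theta_j}$, with action-angle variables $(I,\theta)$, and finitely many real parameters $\xi_l$. Put $P=(I,\xi)$. The index $\iota$ runs over both oscillators and parameters, and $\partial_\iota$ stands for $\partial_{z_j}$, $\partial_{\bar z_j}$ or $\partial_{\xi_l}$. Each index has a weight $0<\rho_\iota\le A$, and
$$\sum_\iota(\rho_\iota/A)^t\le K_0/t\qquad(0<t\le1).\tag{1}$$
Thus every fixed positive power of the weights has a small sum when $A$ is small.

Fix an integer $c\ge4$ and set
$$w_j=\ln(1/\rho_j),\qquad w(n)=\sum_j|n_j|w_j,\qquad \|P\|=\max_\iota\rho_\iota^{4c}|P_\iota|.$$
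Distances between values of $P$ refer to this norm. We use three sets:

- $\mathcal B$ is the complex polydisc $|z_j|,|\bar z_j|<\rho_j^{1/2}$, $|\xi_l|<\rho_l$, with $z,\bar z$ independent.
- $\mathcal B_0$ is the set of real points with $|z_j|\le\rho_j^{3/4}$, $|\xi_l|\le\rho_l^{3/2}$.
- $Q$ is the real box $|P_\iota|\le\rho_\iota$.

The Hamiltonian is $h(P)+R(z,\bar z,\xi)$, where $h$ is a real polynomial. Put $\omega^0=\nabla_Ih$. States and parameters are weighted by a density $F$, and $F(S)$ denotes its integral over a set $S$. We assume the following.

**(A1)** $R$ is holomorphic on $\mathcal B$ and real at real points, $R(0)=0$, and $|\partial_\iota R|\le\rho_\iota^{100c}$.

**(A2)** At complex $P$ within distance $\rho_j^{4c}$ of $Q$, directional derivatives obey $|\partial_V\omega^0_j|\le\rho_j^{-4c-1}\|V\|$.

**(A3)** For each $j$ there is a real vector $V^j=(e_j,v^j)$, with $e_j$ the $j$th unit vector, such that $\|V^j\|\le1$, $\sum_l\rho_l^{-c}|v^j_l|\le\rho_j^{-c-1}$, and
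$$-\partial_{V^j}\omega^0_j-\sum_{m\ne j}\frac{\rho_j}{\rho_m}\,|\partial_{V^j}\omega^0_m|\ge\rho_j\quad\text{on }Q.$$

**(A4)** On the real part of $\mathcal B$, $F$ is smooth and positive, has mass at most one, and satisfies $|\partial_\iota\ln F|\le\rho_\iota^{-c}$.

**Proposition 1.** *If $A\le A_0(c,K_0)$, there is a compact union $\mathcal T$ of invariant tori with $F(\mathcal T)\ge F(\mathcal B_0)-A$. Each torus has fixed $\xi$ and the form*
$$\theta\mapsto\big(I+\alpha(\theta),\ \theta+\beta(\theta)\big),\qquad \rho_j^{3c}\le I_j\le\rho_j^{3/2},\quad|\xi_l|\le\rho_l^{3/2}.$$
*The functions $\alpha_j,\beta_j$ are holomorphic and bounded by $\rho_j^{4c}$ on the strip $\{|\mathrm{Im}\,\theta_m|<w_m/16\text{ for all }m\}$. The motion is $\theta\mapsto\theta+\omega t$, where*
$$|\omega_j-\omega^0_j(P)|\le1,\qquad|n\cdot\omega|\ge e^{-8c\,w(n)}\quad(n\in\mathbb Z^N\setminus\{0\}).\tag{2}$$

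*Proof.* All smallness conditions on $A$ below depend only on $c$ and $K_0$.

*Step 1: scales.* Put
$$\mu_k=A^{(3/2)^k},\quad r_k=\mu_k^{10c},\quad\sigma_k=\frac1{100(k+1)^2},\quad T_k=\frac{120c}{\sigma_k}\ln\frac1{\mu_k}.$$
Let $s_0=1/8$ and $s_{k+1}=s_k-3\sigma_k$, so that $s_k>1/16$. Call $\iota$ *active* at step $k$ if $\rho_\iota\ge\mu_k$. Let $\mathcal N_k$ consist of the $n\neq0$ supported on active oscillators with $w(n)\le T_k$.

For $t=\sigma_k/(240c)$, condition (1) gives
$$\sum_{n\in\mathbb Z^N}e^{-tw(n)}=\prod_j\frac{1+\rho_j^t}{1-\rho_j^t}\le e^{4K_0/t^2}\le\mu_k^{-1/2}.\tag{3}$$
The last inequality holds for all $k$ when $A$ is small, because $t^{-2}$ is polynomial in $k$. Since $e^{tT_k}=\mu_k^{-1/2}$, we get $\#\mathcal N_k\le\mu_k^{-1}$. Also $\sigma_k^{-1}\le\mu_k^{-1}$, and $|n|_1\le T_k\le\mu_k^{-1}$ on $\mathcal N_k$.

Let $R_k$ be $R$ with all inactive variables set to zero. By (A1),
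$$|R_0|\le\mu_0^{100c},\qquad|R_{k+1}-R_k|\le2\sum_{\rho_\iota<\mu_k}\rho_\iota^{100c+1/2}\le\mu_k^{100c}.\tag{4}$$

*Step 2: iteration.* Let $\mathcal D(G,r,s)$ be the complex domain $\mathrm{dist}(P,G)<r$, $|\mathrm{Im}\,\theta_j|<sw_j$. Starting from
$$G_0=\{\rho_j^{3c}\le I_j\le\rho_j^{3/2},\ |\xi_l|\le\rho_l^{3/2}\},$$
we construct decreasing compact sets $G_k$, domains $\mathcal D_k=\mathcal D(G_k,r_k,s_k)$ and maps $\Phi_k:\mathcal D_k\to\mathcal D_0$. Each $\Phi_k$ is holomorphic, real at real points, injective and symplectic. It fixes $\xi$ and moves $I_j,\theta_j$ by at most $\rho_j^{4c}\sum_{i<k}\mu_i\le\rho_j^{4c}$. Moreover,
$$(h+R_k)\circ\Phi_k=h_k(P)+f_k(P,\theta),\qquad|f_k|\le\mu_k^{60c}\ \text{ on }\mathcal D_k.\tag{5}$$
Here $h_k=h+\sum_{i<k}[f_i]$, and brackets denote the angular average. Both $f_k$ and $\Phi_k-\mathrm{id}$ are independent of the inactive angles.

The displacement bound makes the left side of (5) well defined. Indeed, on $\Phi_k(\mathcal D_k)$ each active $P_\iota$ is within $\rho_\iota^{6c}+\rho_\iota^{4c}$ of its range in $G_0$. Hence, for active indices, $\mathrm{Re}\,I_j>0$, $|z_j|,|\bar z_j|\le2\rho_j^{5/8}$ and $|\xi_l|<\rho_l$. Inactive variables enter only through the polynomial $h$.

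For $k=0$ take $\Phi_0=\mathrm{id}$ and $f_0=R_0$. Given step $k$, put $\omega^k=\nabla_Ih_k$. Suppose $P\in G_k$, and either $P'\in G_k$ or $\|P'-P\|<r_k/2$. Then
$$\big|(\omega^k_m-\omega^0_m)(P')-(\omega^k_m-\omega^0_m)(P)\big|\le\rho_m^{4c}\|P'-P\|.\tag{6}$$
Indeed, $[f_i]$ contributes at most $16\rho_m^{4c}\mu_i^{60c}r_i^{-2}\|P'-P\|$. If $\|P'-P\|<r_i/2$, this is Cauchy's estimate for second derivatives along the segment. Otherwise it follows from Cauchy's estimate for first derivatives at the two endpoints.

Now drop the index $k$ from $\mu,r,s,\sigma,f$, and define
$$G_{k+1}=\{P\in G_k:\ |n\cdot\omega^k(P)|\ge\mu^{5c}\text{ for all }n\in\mathcal N_k\}.$$
By (A2) and (6), these divisors change by at most $\mu^{6c-2}$ within distance $r/2$ of $G_{k+1}$. They therefore stay above $\mu^{5c}/2$ there.

Write $f=[f]+f'+f''$, where $f'$ contains the harmonics in $\mathcal N_k$, and set
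$$\chi=\sum_{n\in\mathcal N_k}\frac{\hat f_n(P)\,e^{in\cdot\theta}}{i\,n\cdot\omega^k(P)}.$$
We have $|\hat f_n|\le\mu^{60c}e^{-sw(n)}$. By (3) and $e^{-\sigma T_k/2}=\mu^{60c}$, on $\mathcal D'=\mathcal D(G_{k+1},r/2,s-\sigma)$,
$$|f'|\le\mu^{60c-1},\qquad|f''|\le\mu^{120c-1},\qquad|\chi|\le\mu^{55c-1}.$$
Cauchy's estimate gives $|\partial_{I_j}\chi|,|\partial_{\theta_j}\chi|\le\rho_j^{4c}\mu^{44c}$ on $\mathcal D(G_{k+1},r/4,s-2\sigma)$. For the second bound we used that $\partial_{\theta_j}\chi=0$ unless $\rho_j\ge\mu$.

The Hamiltonian flow $\phi^t$ of $\chi$, $0\le t\le1$, thus maps $\mathcal D_{k+1}$ into this last domain. For any holomorphic $g$ on $\mathcal D'$, another Cauchy estimate gives
$$|g\circ\phi^t-g|\le\mu^{34c}\sup_{\mathcal D'}|g|\quad\text{on }\mathcal D_{k+1}.\tag{7}$$

Put $\Phi_{k+1}=\Phi_k\circ\phi^1$. The derivative of $h_k$ along $\phi^t$ is $-f'$, so
$$f_{k+1}=f''+(f\circ\phi^1-f)-\int_0^1(f'\circ\phi^t-f')\,dt+(R_{k+1}-R_k)\circ\Phi_{k+1}.$$
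By (4) and (7), $|f_{k+1}|\le4\mu^{94c-1}\le\mu^{90c}=\mu_{k+1}^{60c}$. The other inductive properties follow from the construction.

*Step 3: the limit.* Let $G=\bigcap_kG_k$. Applying (7) to the components of $\Phi_k-\mathrm{id}$ shows that $\Phi_k$ converges to a map $\Phi$, uniformly for $P\in G$ and $|\mathrm{Im}\,\theta_j|<w_j/16$. Also $\omega^k\to\omega$ on $G$, with $|\omega_j-\omega^k_j|\le2\mu_k^{50c}$.

For large $k$ we have $R_k=R$. The curve $\Phi_k(P,\theta+\omega^kt)$ then solves Hamilton's equations up to an error $O(\mu_k^{60c}r_k^{-2})$, so its limit is a solution. Set $\mathcal T=\Phi(G\times\mathbb T^N)$.

Given $n\ne0$, take the least $k$ with $\ln(1/\mu_k)\ge w(n)$. Then $n\in\mathcal N_k$ and $\ln(1/\mu_k)\le\frac32w(n)$. Hence $|n\cdot\omega|\ge\mu_k^{5c}/2\ge e^{-8cw(n)}$, which proves (2).

*Step 4: measure.* By (A4), $\ln F$ varies by at most 4 over the disc $|z_j|\le\rho_j^c$ when the other variables are fixed. So $F(\{I_j<\rho_j^{3c}\})\le e^4\rho_j^c$, and
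$$F(G_0\times\mathbb T^N)\ge F(\mathcal B_0)-A/3.$$

Fix $n\in\mathcal N_k$ and choose $j$ maximizing $|n_j|\rho_j$. Then $j$ is active and $|n_m|\le|n_j|\rho_j/\rho_m$ for all $m$. If $P$ and $P+tV^j$ lie in $G_k$, then (A3) and (6) give
$$|n\cdot\omega^k(P+tV^j)-n\cdot\omega^k(P)|\ge|n_j|\rho_j|t|\Big(1-\sum_m\rho_m^{4c-1}\Big)\ge\tfrac12\mu_k|t|.$$
On each line parallel to $V^j$, the points removed because of $n$ therefore lie in a $t$-interval of length $4\mu_k^{5c-1}$.

Start at one such point and move along the line, at fixed angles, with $|t|\le\mu_k^{4c}$. By (A3) we remain in $\mathcal B$. Since $|dz_j/dt|\le\rho_j^{-3c/2}$,
$$\Big|\frac{d\ln F}{dt}\Big|\le2\rho_j^{-5c/2}+\rho_j^{-c-1}\le\mu_k^{-4c}.$$
So the removed points carry at most a fraction $2e^2\mu_k^{c-1}$ of the mass of the line. By Fubini's theorem and $\#\mathcal N_k\le\mu_k^{-1}$, the total mass removed is at most $2e^2\sum_k\mu_k^{c-2}\le A/3$.

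Finally, on $G\times\mathbb T^N$ the map $\Phi_k$ moves $z_j$ by at most $\rho_j^{2c}$, so $F\circ\Phi_k\ge(1-A/3)F$. It is injective and preserves volume. Hence $F(\Phi_k(G\times\mathbb T^N))\ge F(\mathcal B_0)-A$. Every neighborhood of the compact set $\mathcal T$ contains these images for large $k$, so $\mathcal T$ obeys the same bound. ∎

## III. Localized Dynamics of the Disordered Klein-Gordon Chain

### A. The Quartic Model and the Main Theorem

We consider the Hamiltonian studied in Ref. [3],
$$H=\sum_l\Big[\frac{p_l^2}2+\frac{\epsilon_l}2x_l^2+\frac14x_l^4+\frac1{2W}(x_{l+1}-x_l)^2\Big]=\sum_lE_l=E.\tag{8}$$
The $\epsilon_l$ are independent and uniform on $[\frac12,\frac32]$, and $W>0$ is the disorder strength. There are $N=2L+1$ particles at the sites $|l|\le L$, with fixed ends. We allow $L=\infty$, in which case the flow on $\ell^2$ is globally defined by conservation of energy. Spreading is measured by
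$$m_2=\sum_l(l-\bar l)^2E_l/E,\qquad\bar l=\sum_l l\,E_l/E.$$

Take any deterministic profile with $|x^0_l|+|p^0_l|\le Ae^{-a|l|}$. The initial value of $u=(x,p)$ is
$$x_l(0)=x^0_l+A^\kappa e^{-a|l|}\eta_l,\qquad p_l(0)=p^0_l+A^\kappa e^{-a|l|}\eta'_l,\tag{9}$$
where $\eta_l,\eta_l'$ are standard Gaussian variables, independent of each other and of the disorder.

**Theorem.** *Let $W>0$ and let $\kappa\ge1$ be an integer. There is $a_0(W,\kappa)>0$ with the following property. For every $0<a\le a_0$ and $\delta>0$ there are $A_0,K>0$, independent of $L\le\infty$ and of the profile, such that for $0<A\le A_0$ both statements below hold with probability at least $1-\delta$.*

*(i) For all $t\in\mathbb R$ and all $l$,*
$$|x_l(t)|+|p_l(t)|\le KAe^{-a|l|/2}.$$

*(ii) The solution is $u(t)=U(\omega t)$, where $U:\mathbb T^N\to\ell^2$ is a continuous embedding and the $\omega_j$ are rationally independent. For $N=\infty$ the torus has the product topology. For $N<\infty$ it is analytic and Lagrangian, and all Lyapunov exponents of the orbit vanish.*

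Part (i) gives $\sup_tm_2(t)\le K'A^2/E$. For the single-site profile $x^0_0=A$ and any $\kappa\ge2$, we have $E\ge A^2/16$ with probability tending to one. In that case
$$\sup_{t\in\mathbb R}m_2(t)\le16K',$$
with a bound independent of $A$ and of the length of the chain.

Until the last paragraphs of the proof, $L$ is finite.

### B. Modes of the Harmonic Chain

Let $\mathcal L=\epsilon-W^{-1}\Delta$, where $\Delta$ is the lattice Laplacian. Its eigenvalues $\lambda_j=\nu_j^2$ lie in $[\frac12,\frac32+\frac4W]$. Let $\psi_j$ be real orthonormal eigenvectors, and write $\langle y\rangle=1+|y|$.

We use three published facts.

- *Localization* [19,20]. There are $C,\gamma>0$, depending only on $W$, such that $\mathbb E\sum_j|\psi_j(l)\psi_j(l')|\le Ce^{-2\gamma|l-l'|}$.
- *Minami's estimate* [21]. On $N'$ sites, an interval $J$ contains two or more eigenvalues with probability at most $(\pi N'|J|)^2$.
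- *The sublevel estimate* [22]. If $|f^{(i)}|\ge b$ on an interval, with $i\ge1$, then the subset where $|f|\le v$ has length at most $C_i(v/b)^{1/i}$.

**Lemma 1.** *For $M\ge2$ and $\delta>0$ there is $K=K(W,M,\delta)$ such that the following holds with probability at least $1-\delta$. The modes can be assigned centers $y_j$, and numbered, so that:*

*(a) $|\psi_j(l)|\le K\langle y_j\rangle^3e^{-\gamma|l-y_j|}$;*

*(b) $j/K\le\langle y_j\rangle\le Kj$ and $\sum_l\psi_j(l)^4\ge1/(K\langle y_j\rangle)$;*

*(c) $|n\cdot\nu|\ge K^{-1}\langle Y\rangle^{-K}$ for every integer vector $n$ with $0<|n|_1\le M$ supported on modes with $|y_j|\le Y$.*

*Proof.* By localization and Markov's inequality, with probability at least $1-\delta/2$,
$$|\psi_j(l)\psi_j(l')|\le K\langle l'\rangle^2e^{-\gamma|l-l'|}\quad\text{for all }j,l,l'.$$
Since $\sum_l\langle l\rangle^{-2}<4$, there is a site $y_j$ with $|\psi_j(y_j)|\ge1/(2\langle y_j\rangle)$. Taking $l'=y_j$ proves (a).

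Number the modes by increasing $|y_j|$. By (a), for a large constant $K'$, each mode with $|y_j|\le Y$ has at least half of its squared norm in $|l|\le2Y+K'$. Orthonormality allows at most $K\langle Y\rangle$ such modes, and the Cauchy-Schwarz inequality gives the bound on $\sum_l\psi_j(l)^4$.

Conversely, let $|l|\le Y\le L$. After enlarging $K'$, the modes with $|y_j|>2Y+K'$ contribute at most $\frac12$ to $\sum_j\psi_j(l)^2=1$. Summing over $l$ shows that more than $Y$ modes have $|y_j|\le2Y+K'$. Together with $|y_j|\le L$, this proves (b).

For (c), first restrict $\mathcal L$ to a box $|l|\le r$, and let $\nu^{(r)}$ be its frequencies. We claim that, for small $g>0$,
$$\mathbb P\Big(\min_{0<|n|_1\le M}|n\cdot\nu^{(r)}|\le g^{M(M+3)}\Big)\le C\langle r\rangle^Mg,\tag{10}$$
where $C=C(W,M)$. By Minami's estimate, all eigenvalue gaps exceed $g$ except with probability $C\langle r\rangle^2g$. Add to every $\epsilon_l$ in the box the same number $s$, uniform on $[0,g^{M+1}]$. This changes the law of the disorder by at most $(2r+1)g^{M+1}$ in total variation. It turns $n\cdot\nu^{(r)}$ into
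$$f(s)=\sum_jn_j\big(\lambda^{(r)}_j+s\big)^{1/2}.$$

The derivative $f^{(i)}(0)$ is a nonzero multiple of $\sum_jn_j\nu^{(r)}_j(\lambda_j^{(r)})^{-i}$. These sums form a Vandermonde system with at most $M$ nodes, separated by $g/C$. Hence $|f^{(i)}(0)|\ge g^M/C$ for some $0\le i<M$, and half of this bound persists on $[0,g^{M+1}]$.

If $i=0$, the set where $|f|\le g^{M(M+3)}$ is empty. Otherwise the sublevel estimate bounds its length by $Cg^{M+2}$, which is a fraction $Cg$ of the interval. Summing over $n$ proves (10).

Apply (10) to every $r\le L$, with $g_r=\delta\langle r\rangle^{-M-2}/C'$ and $C'$ large. With probability at least $1-\delta/2$, all these combinations in every box exceed $v_r=g_r^{M(M+3)}$. In particular, so do the eigenvalue gaps.

Given $Y$, take $r=\min(L,2Y+K'')$ with $K''$ large. If $r=L$, (c) follows. Otherwise, by (a), the truncations of the modes with $|y_j|\le Y$ are orthonormal eigenvectors of the box up to errors $K\langle r\rangle^3e^{-\gamma r/2}$. For large $K''$ these errors are an arbitrarily small multiple of $v_r$. Each truncation is then close to a different eigenvector of the box, and the corresponding frequencies differ by at most $v_r/(2M)$. Thus $|n\cdot\nu|\ge v_r/2$. ∎

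### C. Amplitude and Disorder Together Tune Single Frequencies

Set $c=2\kappa+2$ and $M=200c+4$, and fix a realization $\epsilon$ as in Lemma 1. We study the chain with disorder $\epsilon+\xi$, while keeping the modes of $\epsilon$ as coordinates.

A mode has position $y_j$, and the parameter $\xi_l$ has position $l$. Denote either position by $y_\iota$ and put $\rho_\iota=Ae^{-a|y_\iota|}$. Condition (1) follows from Lemma 1(b). Take the $\xi_l$ to be independent centered Gaussian variables with standard deviation $\rho_l^2$. They will be removed in Sec. III D.

In the coordinates $z_j=(\nu_j\,\psi_j\cdot x+i\,\psi_j\cdot p)/\sqrt{2\nu_j}$,
$$H=H_2+H_4,\qquad H_2=\sum_j\nu_j|z_j|^2,\qquad H_4=\sum_l\Big(\frac{\xi_l}2x_l^2+\frac14x_l^4\Big),$$
where $x_l=\sum_j\psi_j(l)(z_j+\bar z_j)/\sqrt{2\nu_j}$. Let $F_0$ be the Gaussian density of $(z(0),\xi)$.

**Lemma 2.** *If $a\le a_0(W,\kappa)$ and $A\le A_0(W,\kappa,a,\delta)$, there is an injective holomorphic symplectic map $\Psi$ on $\mathcal B$, real at real points and fixing $\xi$, such that $H\circ\Psi=h+R$ and $F=F_0\circ\Psi$ satisfy (A1)–(A4). Its inverse extends to the dilated polydisc $\frac32\mathcal B$. Both maps move $z_j,\bar z_j$ by at most $\rho_j^{5/4}$. At fixed $\xi$, both have Lipschitz constant at most 2 in the norm $\sum_j\rho_j(|z_j|+|\bar z_j|)$.*

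*Proof.* The constants $\gamma$ and $K$ may change finitely many times. The first depends only on $W,\kappa$, and the second also on $a,\delta$. Write $X\lesssim_\iota X'$ for $X\le K\langle y_\iota\rangle^KX'$. For small $A$ this implies $X\le\rho_\iota^{-1/8}X'$, uniformly in $\iota$.

We have $\rho_{\iota'}/\rho_\iota\le e^{a|y_\iota-y_{\iota'}|}$. So Lemma 1(b) gives
$$\sum_{\iota'}\langle y_{\iota'}\rangle^K\rho_{\iota'}^b\,e^{-\gamma|y_\iota-y_{\iota'}|}\lesssim_\iota\rho_\iota^b\qquad\text{if }a|b|\le\gamma/2.\tag{11}$$
All degrees and exponents below are bounded in terms of $\kappa$. We choose $a_0$ so small that every factor $e^{\mathrm{const}\cdot a|y_\iota-y_{\iota'}|}$ they produce is absorbed by the exponential decay.

*Normal form.* Give $z_j,\bar z_j$ degree one and $\xi_l$ degree two. Call a homogeneous polynomial *local* if each coefficient is at most $K\langle y\rangle^Ke^{-\gamma\,\mathrm{diam}}$ in modulus. Here diam is the diameter of the positions in the monomial, and $y$ is any one of them. By Lemma 1(a), $H_4$ is local.

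The Poisson bracket of local polynomials of degrees $d,d'$ is local of degree $d+d'-2$. Indeed, two contracted monomials share a mode $j$. The sum of their diameters bounds both the new diameter and the distance from $y_j$ to any remaining position. Half of the decay then suffices to sum over $j$.

By Lemma 1(c), dividing each monomial $z^n\bar z^{n'}\xi^q$ of degree at most $M$, with $n\ne n'$, by $(n-n')\cdot\nu$ also preserves locality.

Birkhoff's procedure therefore yields real local generators $\chi_4,\chi_6,\dots,\chi_M$, where $\{H_2,\chi_d\}$ cancels the angle-dependent terms of degree $d$. Let $\Psi$ be the composition of their time-one flows. Taylor's formula gives $H\circ\Psi=h+R$, with
$$h=H_2+Z_4(P)+\dots+Z_M(P),\qquad Z_4=[H_4],$$
and all $Z_d$ local. The remainder is a sum of boundedly many integrals over $[0,1]$, with bounded weights, of terms $S\circ\Psi'$. Here $S$ is local of degree at least $M+2$, and $\Psi'$ is a composition of the flows for times in $[0,1]$.

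*Flows and (A1).* For a local $S$ of degree $d$, (11) gives on $2\mathcal B$
$$|\partial_\iota S|\lesssim_\iota\rho_\iota^{(d-\deg\iota)/2}.\tag{12}$$
In the same way, the vector field $X$ of any generator satisfies
$$|X_j|\lesssim_j\rho_j^{3/2},\qquad\sum_j\rho_j^b|\partial_\iota X_j|\lesssim_\iota\rho_\iota^{b+1/2},\qquad b\in\{-c,\ 1,\ 100c+1\}.$$
Thus all the above compositions, and their inverses, map $\frac32\mathcal B$ into $2\mathcal B$ and move $z_j,\bar z_j$ by at most $\rho_j^{5/4}$. By Gronwall's inequality, their Jacobians have norm at most 2 on $\ell^1$ with weights $\rho_\iota^b$.

The case $b=1$ is the Lipschitz claim. In general, the chain rule shows that if $|\partial_\iota g|\le\rho_\iota^b$ on $2\mathcal B$ for all $\iota$, then
$$|\partial_\iota(g\circ\Psi')|\le2\rho_\iota^b.\tag{13}$$
The same implication holds on the real parts of these domains. For the remainder terms, (12) gives $|\partial_\iota S|\le\rho_\iota^{100c+1}$. So (13) proves (A1).

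*(A2).* At the points in question, $|P_\iota|\le2e^{4ca|y_\iota-y_j|}$. Also $|V_\iota|\le\|V\|\rho_j^{-4c}e^{4ca|y_\iota-y_j|}$. Locality of the $Z_d$ gives $|\partial_V\omega_j^0|\lesssim_j\rho_j^{-4c}\|V\|$.

*(A3).* Put $B_{lj}=\psi_j(l)^2/\nu_j$ and $d_j=\sum_lB_{lj}^2$. Averaging over the angles gives
$$[x_l^2]=(BI)_l,\qquad[x_l^4]=3(BI)_l^2-\tfrac32\sum_jB_{lj}^2I_j^2.$$
Consequently
$$\partial_{I_m}Z_4=\tfrac12\sum_lB_{lm}\big(\xi_l+3(BI)_l\big)-\tfrac34d_mI_m.$$
Choose $v^j_l=-3B_{lj}$. Then $\xi+3BI$ is constant along $V^j=(e_j,v^j)$, and
$$\partial_{V^j}\partial_{I_m}Z_4=-\tfrac34\,d_j\,\delta_{jm}.\tag{14}$$
This identity requires no invertibility of $B$.

By Lemma 1(b), $d_j\ge\rho_j^{1/8}$. The required bounds on $V^j$ follow from Lemma 1(a) and (11). Each $Z_d$ with $d\ge6$ is at least cubic in $P$, so on $Q$
$$\sum_{d\ge6}\sum_m\frac{\rho_j}{\rho_m}\,|\partial_{V^j}\partial_{I_m}Z_d|\lesssim_j\rho_j.$$
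The left side of the inequality in (A3) is therefore at least $\frac34\rho_j^{1/8}-\rho_j^{7/8}\ge\rho_j$.

*(A4).* On $2\mathcal B$ we have $|x_l|+|p_l|\le1$ by (11). The noise in (9) has standard deviation at least $\rho_l^\kappa$. At real points, the derivatives of $\ln F_0$ in $x_l$ and $p_l$ are therefore at most $2\rho_l^{-2\kappa}$. Hence
$$|\partial_{z_j}\ln F_0|\lesssim_j\rho_j^{-2\kappa},\qquad|\partial_{\xi_l}\ln F_0|\le2\rho_l^{-3}.$$
Both are at most $\frac12\rho_\iota^{-c}$, and (13) applies. The mass of $F$ is at most one because $\Psi$ is injective and preserves volume. ∎

### D. Localization Persists for All Times

*Proof of the Theorem.* Fix $\epsilon$ as in Lemma 1. With probability at least $1-\delta$, the variables $|\eta_l|$, $|\eta'_l|$ and $|\xi_l|/\rho_l^2$ are at most $K\langle l\rangle$ for all $l$. On this event $|z_j(0)|\lesssim_j\rho_j$, and $\Psi^{-1}(z(0),\xi)\in\mathcal B_0$. Thus $F(\mathcal B_0)\ge1-\delta$.

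By Proposition 1, with probability at least $1-2\delta-A$ this event occurs and $(z(0),\xi)\in\Psi(\mathcal T)$. Let $U$ parametrize the corresponding torus in the variables $(x,p)$, with the origin of the angles chosen so that $U(0)=u(0)$. Then $u(t)=U(\omega t)$.

We record three estimates with constants independent of $L$ and of the realization. They use $j/K\le w_j\le Kj\ln(1/A)$, which follows from Lemma 1(b). Write $|n|_*=\sum_jj|n_j|$.

First, the displacement bounds in Proposition 1 and Lemma 2 give $|z_j|\le|z_j(0)|+\rho_j$ on the torus. By (11), $|U_l|\le K\langle l\rangle^K\rho_l$. Also $U_l$ is holomorphic and bounded by one on the strip of Proposition 1. Hence
$$|U_l(\theta)|\le KAe^{-a|l|/2},\qquad|\hat U_l(n)|\le e^{-|n|_*/K}.\tag{15}$$

Second, (2) and the locality of the $Z_d$ give
$$|\omega_j|\le K,\qquad|n\cdot\omega|\ge A^{K|n|_*}\quad(n\ne0).\tag{16}$$

Third, with angular distances measured on the circle,
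$$|\theta_j-\theta'_j|\le A^{-Kj}\|U(\theta)-U(\theta')\|_{\ell^2}+\tfrac12\sup_m|\theta_m-\theta'_m|.\tag{17}$$
To see this, note that $I_j+\alpha_j\ge\rho_j^{3c}/2$. The Lipschitz bound for $\Psi^{-1}$ then shows that the two values of $\theta_j+\beta_j(\theta)$ differ by at most $\rho_j^{-2c-1}\|U(\theta)-U(\theta')\|_{\ell^2}$. Cauchy's estimate gives $|\beta_j(\theta)-\beta_j(\theta')|\le16\rho_j^{4c}\sup_m|\theta_m-\theta'_m|$. Together these prove (17).

*Removal of $\xi$.* Let $\mathcal E_L$ be the set of pairs (disorder, initial state) whose solution has the form $U(\omega t)$ with (15)–(17). These conditions define a compact set of pairs $(U,\omega)$, so $\mathcal E_L$ is closed. Integrating over $\epsilon$, we have shown
$$\mathbb P\big((\epsilon+\xi,u(0))\in\mathcal E_L\big)\ge1-3\delta-A.$$
Shifting a uniform variable on a unit interval by $s$ changes its law by at most $|s|$ in total variation. So the laws of $\epsilon+\xi$ and $\epsilon$ differ by at most $\sum_l\mathbb E|\xi_l|\le\sum_l\rho_l^2\le A$. Both variables are independent of $u(0)$. For $A\le\delta/2$ we conclude that
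$$\mathbb P\big((\epsilon,u(0))\in\mathcal E_L\big)\ge1-4\delta.\tag{18}$$

*Finite chains.* On $\mathcal E_L$, (15) gives part (i) and analyticity, and (16) gives rational independence. Taking the maximum over $j$ in (17) shows that $U$ is an injective immersion.

The pullback of the symplectic form by $U$ is invariant under a linear flow with dense orbits, so it has constant coefficients. It is also exact, so it vanishes. This standard argument of Herman shows that the torus is Lagrangian.

The vectors $\partial_{\theta_j}U(\omega t)$ solve the variational equation, and any other solution has constant symplectic products with them. Its normal component is therefore bounded, and its tangential component grows at most linearly. Hence no Lyapunov exponent is positive. Since the exponents sum to zero, they all vanish.

*The infinite chain.* Realize all finite chains by truncating the same disorder and initial state. By (18) and Fatou's lemma, with probability at least $1-4\delta$ the truncated pair belongs to $\mathcal E_L$ for infinitely many $L$. Along a subsequence of these, every frequency and every Fourier coefficient converges.

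The sum of $e^{-|n|_*/K}$ over finitely supported integer sequences is finite. By (15), the maps $U$ therefore converge in $\ell^2$, uniformly on $\mathbb T^\infty$, to a continuous limit. The limiting pair $(U,\omega)$ satisfies (15)–(17). Passing to the limit in the integral form of the equations of motion shows that $U(\omega t)$ is the solution of the infinite chain with initial state (9).

If $U(\theta)=U(\theta')$, then (17) forces $\theta=\theta'$. A continuous injection of the compact space $\mathbb T^\infty$ is an embedding. Replacing $\delta$ by $\delta/4$ completes the proof. ∎

## IV. Conclusions

We have proved that weak, localized and slightly randomized excitations of the disordered KG chain lie on invariant tori with probability close to one. They remain exponentially localized for all time, and their second moment is bounded. This holds at every disorder strength, with an amplitude threshold that is the same for all finite chains and for the infinite chain.

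Unending chaotic spreading, inferred numerically in Ref. [3], is therefore not a general property of this model. At small amplitude its probability tends to zero, and the typical motion is the one anticipated in Ref. [4].

The theorem has three limits. The constants $a_0$ and $A_0$ are small and have not been evaluated, so it makes no claim about the two energies simulated in Ref. [3]. The noise may be smaller than any fixed power of $A$, but the proof needs it, so an exactly single-site state is not covered. Finally, we say nothing about orbits off the tori. Whether some of them spread without bound remains open.
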